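# QUANTUM HODGE NUMBERS AND THE COHOMOLOGY OF MINIMAL MODELS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach nonnegative integers $h^{p,q}_{\rm qu}$ to a complex projective variety with arbitrary singularities. They are computed on a resolution, do not depend on its choice, and equal Batyrev's stringy Hodge numbers whenever a crepant resolution exists. Using them, we extend the equality of Hodge numbers of birational Calabi–Yau manifolds to inequalities between a smooth minimal model and *any* smooth projective birational model. If a birational class contains a smooth minimal model, then its smooth minimal models are exactly the smooth projective members with least total Betti number. In dimension at most 8 they minimize every Hodge number. The independence of the resolution is proved in the Appendix from Iritani's blow-up formula.

## 1. Introduction

Batyrev proved that the stringy $E$-function of a log-terminal variety does not depend on the resolution used to define it [B, Theorem 3.4]. This gives Kontsevich's theorem:

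*Birational Calabi–Yau manifolds have equal Hodge numbers. So do any two crepant resolutions of a projective variety.*

Later work extended this to integral cohomology [M, SS], to quantum cohomology [M, KKPY] and, conditionally, to positive characteristic [ASS]. These results compare two models with the same canonical class. A question going back to Wang [W] asks for a one-sided version: is the cohomology of a minimal model the smallest in its birational class?

**Example 1.1.** Let $X,Y$ be smooth and projective. If there is a birational morphism $Y\to X$, then pull-back is injective and $h^{p,q}(X)\le h^{p,q}(Y)$. If $Y\dashrightarrow X$ is a flip, there is no such pull-back. Batyrev's formula then shows that the leading coefficient of $E(Y)-E(X)$ is positive (see 4.2), but it expresses the other coefficients as alternating sums. The categorical approach meets an obstacle too, since the Bondal–Orlov–Kawamata embedding conjecture is false in general [ZZ].

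For a smooth projective variety $Y$ of dimension $d$, and integers $k$ and $m\ge0$, put
$$w_{k,m}(Y)=\sum_{\substack{p-q=k\\ d-m<p+q\le d+m}}h^{p,q}(Y).$$
This is the sum of $m$ central entries in a column of the Hodge diamond. These sums determine the diamond:
$$h^{p,q}=w_{k,m+1}-w_{k,m},\qquad k=p-q,\quad m=|p+q-d|.\tag{1}$$

**Theorem 1.2.** *Let $X,Y$ be smooth projective varieties of dimension $d$, birational over a projective variety $S$. Assume that $K_X$ is nef over $S$. Then:*

(i) *$w_{k,m}(X)\le w_{k,m}(Y)$ for all $k,m$.*

(ii) *$\sum_i b_i(X)\le\sum_i b_i(Y)$, with equality if and only if $K_Y$ is nef over $S$.*

(iii) *$h^{p,q}(X)\le h^{p,q}(Y)$ if $|p+q-d|\le2$ or $\min(p,q,d-p,d-q)\le2$. In particular, this holds for all $p,q$ when $d\le8$.*

Nothing is assumed about $K_Y$. If it is also nef over $S$, then (i) applies in both directions, and (1) gives the theorem of Kontsevich and Batyrev. We do not prove the inequality in (iii) for all $p,q$ when $d\ge9$.

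The closest earlier work is that of Katzarkov, Kontsevich, Pantev and Yu [KKPY]. The idea of following pieces of quantum cohomology through a weak factorization by means of Iritani's formula [I1] is theirs. So is the observation that a nef canonical class gives a single piece, which they use to reprove the Calabi–Yau case. Here we single out one piece by the class of a point. We then bound its Jordan type using the hard Lefschetz theorem and the Hodge–Riemann relations on $Y$. This recovers information about cohomological degrees, which the quantum decomposition does not preserve. Jordan types are a standard tool for Artinian algebras [IMM].

Section 2 fixes notation. Section 3 defines quantum Hodge numbers and bounds them. Section 4 proves Theorem 1.2, and Section 5 gives applications and questions. The Appendix proves the key statement 3.3.

## 2. Basic definitions and notations

Varieties are irreducible and defined over $\mathbb C$, and resolutions are projective. Let $Y$ be smooth projective of dimension $d$, with a morphism to a projective variety $S$. A curve is **vertical** if it maps to a point of $S$. We say that $Y$ is **non-uniruled over $S$** if a very general point lies on no vertical rational curve.

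This property is birationally invariant over $S$. It holds if $Y\to S$ is birational. It also holds if $K_Y$ is nef over $S$, because a rational curve through a very general point is free and so has negative canonical degree [Ko, II.3.11].

Put
$$H(Y)=H^*(Y,\mathbb C),\qquad H_k(Y)=\bigoplus_{p-q=k}H^{p,q}(Y).$$
Choose a basis $\phi_0=1,\phi_1,\dots,\phi_s$ of $H_0(Y)$ consisting of real classes $\phi_i\in H^{p_i,p_i}$, and put $\tau=\sum t_i\phi_i$. Let $\beta$ run over the effective vertical curve classes in integral homology modulo torsion. The **quantum product over $S$** is defined by the genus zero Gromov–Witten invariants [Be]:
$$\int_Y(a\star b)\cup c=\sum_{\beta}\sum_{n\ge0}\frac{Q^\beta}{n!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,n+3,\beta}.$$
Vertical classes form a face of the monoid of effective classes. So this product is a specialization of the usual big quantum product. It is associative and supercommutative, with unit $1$. Virtual classes are algebraic, so it respects the grading by $k$.

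By the string and divisor axioms, its structure constants have the form $\sum_\beta x^\beta P_\beta$. Here $x^\beta=Q^\beta\exp(\int_\beta\tau)$, and $P_\beta$ involves only the $t_i$ with $p_i\ge2$. Assign weights
$$\operatorname{wt}x^\beta=-K_Y\cdot\beta,\qquad \operatorname{wt}t_i=1-p_i.$$
The dimension axiom says:

(2) for $a\in H^{p,p}(Y)$ and $b\in H^i(Y)$, the component of $a\star b$ in $H^j(Y)$ is homogeneous of weight $(2p+i-j)/2$.

Let $R_Y$ be the ring of finite sums of homogeneous series $\sum x^\beta P_\beta$. Each $P_\beta$ is a polynomial, since its variables have negative weights. Looking at the terms of lowest degree with respect to an ample class shows that $R_Y$ is a domain. Let $F_Y$ be its fraction field. The constant term homomorphism $R_Y\to\mathbb C$ turns $\star$ into the cup product.

Put $A_k(Y)=H_k(Y)\otimes F_Y$. Then $A_0(Y)$ is a finite-dimensional commutative algebra, and each $A_k(Y)$ is a module over it.

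**Proposition 2.1.** *Let $Y$ be non-uniruled over $S$, and let $\varepsilon(a)$ be the coefficient of $\phi_0$ in $a\in A_0(Y)$. Then*
$$a\star[pt]=\varepsilon(a)[pt].$$
*In particular, $\varepsilon:A_0(Y)\to F_Y$ is an algebra homomorphism.*

*Proof.* The image of a genus zero stable map of vertical class $\beta\ne0$ is a union of vertical rational curves, so it misses a very general point. Hence all invariants with $\beta\neq0$ and an insertion $[pt]$ vanish. Only the cup product remains. ∎

## 3. Quantum Hodge numbers

In this section $Y$ is smooth, projective and non-uniruled over $S$.

**Definition 3.1.** Let $\mathfrak m=\ker\varepsilon$. Let $B_k(Y)$ be the submodule of $A_k(Y)$ annihilated by a power of $\mathfrak m$. It is a direct summand, isomorphic to the localization at $\mathfrak m$. Put
$$j_{k,m}(Y/S)=\min_{a\in\mathfrak m}\ \dim_{F_Y}\ker\big((a\star)^m:B_k(Y)\to B_k(Y)\big).$$

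**Remark 3.2.** The elements attaining all these minima form a nonempty Zariski open subset of $\mathfrak m$. We call them **general**. Since $F_Y$ is infinite, the minima are unchanged by field extensions. Every nonempty Euclidean open subset of $\sum_{i\ge1}\mathbb R\phi_i$ is Zariski dense in $\mathfrak m$, and therefore contains general elements.

**Theorem 3.3.** *The numbers $j_{k,m}(Y/S)$ depend only on the birational class of $Y$ over $S$.*

The proof is in the Appendix.

**Definition 3.4.** Let $V\to S$ be a morphism of projective varieties, with $\dim V=d$. Suppose that a resolution $Y$ of $V$ is non-uniruled over $S$. For $0\le p,q\le d$, the **quantum Hodge numbers** are
$$h^{p,q}_{\rm qu}(V/S)=j_{k,m+1}(Y/S)-j_{k,m}(Y/S),\qquad k=p-q,\quad m=|p+q-d|.$$
By 3.3 they do not depend on $Y$. Taking $S=V$ defines $h_{\rm qu}^{p,q}(V)$ for every projective variety $V$.

**Proposition 3.5.** *Quantum Hodge numbers are nonnegative and satisfy*
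$$h_{\rm qu}^{p,q}=h_{\rm qu}^{q,p}=h_{\rm qu}^{d-p,d-q},\qquad h_{\rm qu}^{p,q}\le h_{\rm qu}^{p+1,q+1}\quad\text{for }p+q<d.$$

*Proof.* The difference $j_{k,m+1}-j_{k,m}$ counts the Jordan blocks of size greater than $m$ of a general element acting on $B_k$. So it is nonnegative and nonincreasing in $m$. The Poincaré pairing makes $B_k$ and $B_{-k}$ dual modules, so $j_{k,m}=j_{-k,m}$. ∎

**Theorem 3.6.** *One has $j_{k,m}(Y/S)\le w_{k,m}(Y)$ for all $k,m$.*

*Proof.* Let $\omega$ be an ample class, so that $\omega\in\mathfrak m$. By hard Lefschetz, $\omega^m:H^i\to H^{i+2m}$ is injective for $i\le d-m$ and surjective for $i\ge d-m$. Writing $h_k^i=\dim(H_k\cap H^i)$, we get
$$\dim\ker(\omega^m\cup\,|\,H_k)=\sum_{i>d-m}(h_k^i-h_k^{i+2m})=w_{k,m}(Y).\tag{3}$$
The matrix of $(\omega\star)^m$ on $A_k$ has entries in $R_Y$ and specializes to that of $\omega^m\cup$. Rank cannot increase under specialization. So the kernel of $(\omega\star)^m$ on $A_k$, and hence on $B_k$, has dimension at most $w_{k,m}(Y)$. ∎

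**Theorem 3.7.** *If $K_Y$ is nef over $S$, then $j_{k,m}(Y/S)=w_{k,m}(Y)$ for all $k,m$. Hence $h^{p,q}_{\rm qu}(Y/S)=h^{p,q}(Y)$.*

*Proof.* Every monomial of $R_Y$ now has weight at most zero. By (2), each $a\in\mathfrak m$ raises cohomological degree by at least $2$. Thus $\mathfrak m$ acts nilpotently and $B_k=A_k$. Moreover, $(a\star)^m$ maps the part of $A_k$ of degree $>d-m$ into the part of degree $>d+m$. Its kernel therefore has dimension at least $w_{k,m}(Y)$. Apply 3.6 and (1). ∎

**Corollary 3.8.** *If a projective variety $V$ with Gorenstein canonical singularities has a crepant resolution, then $h_{\rm qu}^{p,q}(V)=h_{\rm st}^{p,q}(V)$.*

*Proof.* Both sides are the Hodge numbers of that resolution, by 3.7 and [B, Theorem 3.12]. ∎

The Hodge–Riemann relations give a further bound.

**Theorem 3.9.** *If $p+q=d+2$ and $k=p-q$, then*
$$j_{k,2}(Y/S)-j_{k,1}(Y/S)\le h^{p,q}(Y).$$

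*Proof.* Fix an ample class $\omega$. Choose a total order on the monomials $x^\beta t^I$ which is compatible with products and first compares $\omega\cdot\beta+|I|$. Call a nonzero element of $R_Y$ with real coefficients positive if its least monomial has positive coefficient. This orders the fraction field $F^+$ of such elements, and $F_Y=F^+(\sqrt{-1})$. A real series with positive constant term is positive.

On $H_k$ consider the nondegenerate Hermitian form
$$h(u,v)=\pm(\sqrt{-1})^k\int_Yu\cup\bar v.$$
By the Hodge–Riemann relations, we may choose the sign so that $h$ is negative definite on the primitive classes of degree $d$. Let $n_+$ be its positive index.

Write $L$ for $\omega\cup$ on $H_k$, and put $N=\ker L\cap\operatorname{im}L$. By (3),
$$\dim N=w_{k,2}(Y)-w_{k,1}(Y)=h^{p,q}(Y).$$
Since $L$ is self-adjoint, $N$ is isotropic, and $N^\perp/N$ is the orthogonal sum of $(\operatorname{im}L)/N$ and $(\ker L)/N$. The second summand is the primitive part of degree $d$, so it is negative definite. The first therefore has positive index $n_+-h^{p,q}(Y)$. Hence there is a subspace $P\subset H_k$ of this dimension on which $h(Lu,Lv)$ is positive definite.

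By 3.2, we can choose a real general $a\in\mathfrak m$ so close to $\omega$ that $h(a\cup u,a\cup v)$ is still positive definite on $P$. Extend $h$ to $A_k$. Then $h(a\star u,a\star v)$ is positive definite on $P\otimes F_Y$, because its leading principal minors have positive constant terms.

Gromov–Witten invariants of real classes are real, so $a\star$ is self-adjoint. Thus $N'=\ker(a\star)\cap\operatorname{im}(a\star)\subset A_k$ is orthogonal to $\operatorname{im}(a\star)$. It follows that $h$ is positive semidefinite on
$$a\star(P\otimes F_Y)\ \oplus\ N'.$$
This space has dimension at most $n_+$, so $\dim N'\le h^{p,q}(Y)$. Finally, $\dim N'$ counts the nilpotent Jordan blocks of $a\star$ of size at least two. Exactly $j_{k,2}-j_{k,1}$ of these belong to $B_k$. ∎

## 4. Hodge numbers of minimal models

Let $X,Y,S$ be as in 1.2. Choose a common resolution $\pi:W\to X$, $\rho:W\to Y$ whose exceptional divisors $D_i$ together have simple normal crossings. Write
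$$K_W=\pi^*K_X+\sum a_iD_i=\rho^*K_Y+\sum b_iD_i,\qquad \Delta=\sum(a_i-b_i)D_i.$$
The divisor $-\Delta$ is $\rho$-nef and $\rho_*\Delta$ is effective. So the negativity lemma [KM, Lemma 3.39] gives:

**Proposition 4.1.** *The divisor $\Delta$ is effective. Each fibre of $\rho$ is either contained in its support or disjoint from it.*

**Proposition 4.2.** *If $\Delta\ne0$, then $\sum_ph^{p,p}(X)<\sum_ph^{p,p}(Y)$.*

*Proof.* Let $D_J^\circ$ be the set of points lying on exactly the $D_j$ with $j\in J$. By [B, Theorem 3.4], the Hodge–Deligne polynomials satisfy
$$E(Y)-E(X)=\sum_JE(D_J^\circ)\left(\prod_{j\in J}\frac{uv-1}{(uv)^{b_j+1}-1}-\prod_{j\in J}\frac{uv-1}{(uv)^{a_j+1}-1}\right).$$
Expand in decreasing total degree. Since $b_j\le a_j$, each nonzero term begins with a positive multiple of a power of $uv$. At least one term is nonzero. So the sum begins with $c(uv)^l$ for some $l$ and some $c>0$.

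Put $\delta_p=h^{p,p}(Y)-h^{p,p}(X)$. Then $\delta_l=c$, $\delta_p=0$ for $p>l$, and $\delta_p=\delta_{d-p}$. In particular $2l\ge d$. If $2l=d$, then $\sum\delta_p=c$. Otherwise, with $m=2l-d-1$,
$$\sum_p\delta_p=2c+w_{0,m}(Y)-w_{0,m}(X).$$
This is positive, because $w_{0,m}(X)=j_{0,m}(X/S)=j_{0,m}(Y/S)\le w_{0,m}(Y)$ by 3.7, 3.3 and 3.6. ∎

Near the edge of the Hodge diamond, mixed Hodge theory suffices. The argument counts divisors of discrepancy one, in the spirit of Shokurov's difficulty.

**Proposition 4.3.** *If $q\le2$, then $h^{p,q}(X)\le h^{p,q}(Y)$.*

*Proof.* We use the following consequence of the Gysin sequences and the bounds on Hodge types in [D].

(∗) Let $T$ be closed of codimension at least $c$ in a smooth variety $V$. The Hodge types $(p,q)$ of $H^i_T(V)$ satisfy $p+q\ge i$ and $q\ge c$. The type $(p,c)$ occurs only for $i=p+c$. Its multiplicity is then $\sum_Ch^{p-c,0}(C)$, where $C$ runs over smooth projective models of the components of $T$ of codimension $c$.

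Let $U$ be the largest common open subset of $X$ and $Y$. Put $T=X\setminus U$ and $T'=Y\setminus U$, and let $D$ be the divisorial part of $T'$. By 4.1, a prime divisor on $X$ has discrepancy zero over $Y$, so it is a divisor on $Y$. Hence $\operatorname{codim}T\ge2$. The components of $D$ are exceptional over $X$, so their strict transforms occur in $\Delta$. By 4.1 again, $\rho^{-1}(D)\subset\operatorname{Supp}\Delta$.

For $i=p+q$, weights give an exact sequence
$$0\to H^{i-1}(U)^{p,q}\to H_T^i(X)^{p,q}\to H^{p,q}(X)\to H^i(U)^{p,q}\to0,$$
and similarly for $Y$. So it suffices to prove
$$\dim H_T^i(X)^{p,q}\le\dim H_{T'}^i(Y)^{p,q}.\tag{4}$$
For $q\le1$ the left side is zero. Let $q=2$. We may assume $p<d$, since $h^{d,2}=h^{d-2,0}$ is a birational invariant.

Blowing up the generic point of a codimension two component of $T$ gives a divisor $G$ of discrepancy $1$ over $X$. We may assume that $G$ lies on $W$. Its centre on $Y$ is contained in $T'$, and its discrepancy over $Y$ is $0$ or $1$.

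- If the discrepancy is $0$, then $G$ is the strict transform of a component of $D$.
- If it is $1$, then the centre has codimension two and $G$ is obtained by blowing up its generic point. This centre is not contained in $D$, because $G$ does not occur in $\Delta$.

We obtain an injection from the codimension two components of $T$ to the components of $T'$ of codimension at most two. Corresponding components are stably birational, so they have the same $h^{p-2,0}$. By (∗), the left side of (4) is at most $s_1+s_2$, where $s_c$ is the sum of $h^{p-2,0}$ over the components of $T'$ of codimension $c$.

Also by (∗), the sequence
$$0\to H_D^{p+2}(Y)^{p,2}\to H_{T'}^{p+2}(Y)^{p,2}\to H^{p+2}_{T'\setminus D}(Y\setminus D)^{p,2}\to0$$
is exact, and its last term has dimension $s_2$. It remains to show that its first term has dimension at least $s_1$.

The space $H_D^p(Y)^{p-1,1}=H_{T'}^p(Y)^{p-1,1}$ has dimension $s_1$. It injects into $H^p(Y)$, because $H^{p-1}(U)^{p-1,1}$ embeds in $H_T^p(X)^{p-1,1}=0$. As $p<d$, multiplication by an ample class embeds it further into $H^{p+2}(Y)$. This embedding factors through $H_D^{p+2}(Y)^{p,2}$. ∎

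**Proof of Theorem 1.2.** Both varieties are non-uniruled over $S$. By 3.7 and 3.3,
$$w_{k,m}(X)=j_{k,m}(Y/S).$$
Thus (i) follows from 3.6.

Summing (i) over $k$, with $m$ large, gives the inequality in (ii). If $K_Y$ is nef over $S$, the reverse inequality holds as well. If it is not, then $\Delta\ne0$, and the inequality for $k=0$ is strict by 4.2.

For (iii), take $m=1$ in (i). This treats $p+q=d$ and $p+q=d+1$. Theorem 3.9 treats $p+q=d+2$, and 4.3 treats $q\le2$. The symmetries of the Hodge diamond give the other stated cases. If $d\le8$ and $3\le p,q\le d-3$, then $|p+q-d|\le d-6\le2$, so every pair $(p,q)$ is covered. ∎

## 5. Further examples and open questions

**Example 5.1.** Let $V$ be projective with Gorenstein canonical singularities, and suppose that it has a crepant resolution. Apply 1.2 with $S=V$. Every resolution $Y$ satisfies
$$\sum_{p,q}h^{p,q}_{\rm st}(V)\le\sum_ib_i(Y).$$
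Equality holds exactly when $Y$ is crepant, since an effective exceptional divisor which is nef over $V$ is zero. If $\dim V\le8$, then
$$h^{p,q}_{\rm st}(V)=\min_Yh^{p,q}(Y),$$
where $Y$ runs over all resolutions.

**Example 5.2.** Let $Y\dashrightarrow X$ be a flip between smooth projective varieties of any dimension, and let $S$ be the base of the flipping contraction. Then both $\sum b_i$ and $\sum h^{p,p}$ strictly decrease. This may be compared with the decrease of the stringy Euler number under toric flips [B, §4].

**Conjecture 5.3** (cf. [W])**.** *Under the assumptions of 1.2, one has $h^{p,q}(X)\le h^{p,q}(Y)$ for all $p,q$.*

**Remark 5.4.** The first case left open is $h^{3,3}$ in dimension nine. The obstacle to our method is that Jordan blocks can become longer under deformation.

**Question 5.5.** *For which $V$ without a crepant resolution does $h^{p,q}_{\rm qu}(V)=h^{p,q}_{\rm st}(V)$ hold?*

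It cannot hold always: stringy Hodge numbers may fail to exist [B, §5], and they may be negative when they do exist [SU].

## 6. Appendix: quantum cohomology of blow-ups

Let $Y$ be non-uniruled over $S$. Let $\varphi:\widetilde Y\to Y$ be the blow-up of a smooth connected subvariety $Z$ of codimension $r\ge2$, with exceptional divisor $E$. Let $\tilde t_i$ be the coordinates for a basis $\tilde\phi_i$ of $H_0(\widetilde Y)$ as in Section 2, and put $\partial_i=\partial/\partial\tilde t_i$. With $e=2(r-1)$, consider the domains
$$\Lambda=\mathbb C((y^{-1/e}))[[Q,\tilde t]],\qquad \Lambda_z=\mathbb C[z]((y^{-1/e}))[[Q,\tilde t]].$$
Here $Q$ stands for the vertical Novikov monomials of $Y$. The Novikov monomial of a class $\tilde\beta$ on $\widetilde Y$ is sent to $Q^{\varphi_*\tilde\beta}y^{-E\cdot\tilde\beta}$. Fix an ample class $\xi$ on $Y$, and define a derivation by $\partial_\xi Q^\beta=(\xi\cdot\beta)Q^\beta$.

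**Theorem 6.1** (Iritani)**.** *There exist $\tau\in H_0(Y)\otimes\Lambda$, $\sigma_1,\dots,\sigma_{r-1}\in H_0(Z)\otimes\Lambda$, and a $\Lambda_z$-linear isomorphism*
$$\Psi=(\Psi_Y,\Psi_1,\dots,\Psi_{r-1}):H(\widetilde Y)\otimes\Lambda_z\longrightarrow\big(H(Y)\oplus H(Z)^{\oplus(r-1)}\big)\otimes\Lambda_z$$
*which preserves the grading by $k$ and has the following properties. Products on the target are quantum products at the parameters $\tau$ and $\sigma_j$.*

(a) *The map $\Psi$ commutes with the quantum connections:*
$$\begin{aligned}
\Psi_Y\circ(z\partial_i+\tilde\phi_i\star)&=(z\partial_i+(\partial_i\tau)\star)\circ\Psi_Y,\\
\Psi_j\circ(z\partial_i+\tilde\phi_i\star)&=(z\partial_i+(\partial_i\sigma_j)\star)\circ\Psi_j,\\
\Psi_Y\circ(z\partial_\xi+\varphi^*\xi\,\star)&=(z\partial_\xi+(\xi+\partial_\xi\tau)\star)\circ\Psi_Y,\\
\Psi_Y\circ(zy\partial_y-E\,\star)&=(zy\partial_y+(y\partial_y\tau)\star)\circ\Psi_Y.
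\end{aligned}$$

(b) *At $Q=\tilde t=0$, both $\tau$ and $\Psi_Y(\varphi^*\alpha)-\alpha$, for $\alpha\in H(Y)$, contain only negative powers of $y$.*

(c) *The Jacobian matrix of $(\tau,\sigma_1,\dots,\sigma_{r-1})$ with respect to $\tilde t$ is invertible at $Q=\tilde t=0$.*

This is [I1, Theorem 5.18], specialized in two ways. First, the nonvertical Novikov monomials are set to zero and torsion in curve classes is ignored. Second, the parameter is restricted to $H_0(\widetilde Y)$. The restriction and the assertion about $k$ use the equivariance of $\tau,\sigma_j,\Psi$ under the Hodge group [I2; see also KKPY]. We need only its subgroup $\mathbb C^*$ acting on $H^{p,q}$ with weight $p-q$.

**Proposition 6.2.** *The homomorphisms $R_{\widetilde Y}\to\Lambda$ and $R_Y\to\Lambda$ giving the products in 6.1 are injective.*

*Proof.* The map $\tilde\beta\mapsto(\varphi_*\tilde\beta,E\cdot\tilde\beta)$ is injective. So distinct curve classes on $\widetilde Y$ give distinct monomials in $Q,y$. This proves the first assertion.

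Write $\tau=\sum\tau_i\phi_i$. The second homomorphism sends $\sum x^\beta P_\beta(t_i)$ to
$$\sum_\beta Q^\beta\exp\Big(\int_\beta\tau\Big)P_\beta(\tau_i).$$
For a nonzero series, choose $\beta$ with $P_\beta\ne0$ and $\xi\cdot\beta$ minimal. The coefficient of $Q^\beta$ in the image is a unit times $P_\beta(\tau_i|_{Q=0})$. By (c) and the Jacobian criterion, the series $\tau_i|_{Q=0}$ are algebraically independent over $\mathbb C$. So this coefficient is nonzero. ∎

**Proposition 6.3.** *One has $\varepsilon(\partial_i\tau)=\varepsilon(\tilde\phi_i)$ for all $i$.*

*Proof.* Put $s=\Psi_Y([pt])$. By 2.1 for $\widetilde Y$ and by (a),
$$z\partial_is+(\partial_i\tau)\star s=\varepsilon(\tilde\phi_i)s,\tag{5}$$
$$z\partial_\xi s+(\xi+\partial_\xi\tau)\star s=0,\qquad zy\partial_ys+(y\partial_y\tau)\star s=0.\tag{6}$$
By 2.1 for $Y$, the line spanned by $[pt]$ is stable under these operators. So the same equations hold for the image $\bar s$ of $s$ modulo that line. We claim that $\bar s=0$.

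Suppose not. Give $Q^\beta\tilde t^I$ the order $\xi\cdot\beta+|I|$. This is its eigenvalue under $\theta=\partial_\xi+\sum\tilde t_i\partial_i$. Equations (5) and (6) give
$$z\theta\bar s+(\xi+\theta\tau)\star\bar s=\tilde t_0\bar s.$$
Let $\bar s_\nu$ be the nonzero part of $\bar s$ of least order $\nu$. The series $\theta\tau$ has positive order, and $\star$ is the cup product in order zero. Hence $(z\nu+\xi\cup)\bar s_\nu=0$. Since $\xi\cup$ is nilpotent, $\nu=0$.

By (b), the highest power $y^\lambda$ in $\bar s_0$ has $\lambda<0$. Set $Q=\tilde t=0$ in the second equation of (6), and take the coefficient of $y^\lambda$. Again by (b), the term containing $\tau$ does not contribute. So $z\lambda$ annihilates the leading coefficient of $\bar s_0$, a contradiction.

Thus $s=c\,[pt]$ for some $c\in\Lambda_z$, and $c|_{z=0}\ne0$ by (b). Setting $z=0$ in (5) gives the assertion. ∎

**Proof of Theorem 3.3.** By weak factorization [AKMW, Theorem 0.1.1], a birational map of smooth projective varieties is a composition of blow-ups and blow-downs with smooth connected centres. Each intermediate variety is projective and has a morphism to one of the two ends, hence to $S$. It therefore suffices to compare $Y$ with $\widetilde Y$.

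Let $F$ be the fraction field of $\Lambda$. By 6.2 and 3.2, we may compute both sets of numbers after extending scalars to $F$. By (c), the rule
$$\Phi(\tilde\phi_i)=(\partial_i\tau,\partial_i\sigma_1,\dots,\partial_i\sigma_{r-1})$$
defines an $F$-linear bijection from $H_0(\widetilde Y)\otimes F$ to $\big(H_0(Y)\oplus H_0(Z)^{\oplus(r-1)}\big)\otimes F$. Put $\Psi^0=\Psi|_{z=0}$. It is invertible, and (a) gives
$$\Psi^0(a\star b)=\Phi(a)\star\Psi^0(b).$$
By 6.3,
$$\Phi(\mathfrak m_{\widetilde Y})=\mathfrak m_Y\oplus(H_0(Z)\otimes F)^{\oplus(r-1)}.$$
This space contains $(0,1,\dots,1)$, which acts as the identity on the summands coming from $Z$. Hence $\Psi^0$ maps $B_k(\widetilde Y)$ isomorphically onto $B_k(Y)$.

Under this isomorphism, $a\in\mathfrak m_{\widetilde Y}$ acts as the first component of $\Phi(a)$, and these components fill all of $\mathfrak m_Y$. So the minima defining $j_{k,m}(\widetilde Y/S)$ and $j_{k,m}(Y/S)$ coincide. ∎

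## References

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).

[ASS] T. Annala, M. Satriano, E. Sundbo, *Grothendieck ring of varieties and at-the-characteristic numerical invariants*, arXiv:2610.02690.

[B] V. Batyrev, *Stringy Hodge numbers of varieties with Gorenstein canonical singularities*, arXiv:alg-geom/9711008.

[Be] K. Behrend, *Gromov–Witten invariants in algebraic geometry*, Invent. Math. 127 (1997).

[D] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971), 44 (1974).

[I1] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.

[I2] H. Iritani, *Notes on the decomposition theorem for blowups*, preprint, 2026.

[IMM] A. Iarrobino, P. Macias Marques, C. McDaniel, *Artinian algebras and Jordan type*, J. Commut. Algebra 14 (2022).

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.

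[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

[M] M. McLean, *Birational Calabi–Yau manifolds have the same small quantum products*, Ann. of Math. 191 (2020).

[SS] M. Satriano, E. Sundbo, *K-equivalence and integral cohomology*, arXiv:2601.22085.

[SU] M. Satriano, J. Usatine, *A counter-example to Batyrev's conjecture on the non-negativity of stringy Hodge numbers*, arXiv:2607.19184.

[W] C.-L. Wang, *On the topology of birational minimal models*, J. Differential Geom. 50 (1998).

[ZZ] N. Zhang, S. Zhang, *Counterexamples to the inequality part of the DK conjecture in every dimension at least three*, arXiv:2612.01502.
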